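\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Sn}[1]{\mathbb{S}^{#1}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\hq}{/\!/}

\begin{document}

\title{Finite complexes with the homotopy groups of $\Sn n$ and of $\Sn n\vee\Sn n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper has two parts. The first one shows that a finite complex whose homotopy groups are abstractly isomorphic to those of $\Sn n$ is homotopy equivalent to $\Sn n$. The second one shows that no algorithm can tell whether a simply connected finite complex has the homotopy groups of $\Sn n\vee\Sn n$, and that the same is true with a Moore space in place of the sphere.
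\end{abstract}

\section{Introduction}

In this paper we ask whether a finite complex can be recognized from the list of its homotopy groups. Let's say that a connected space $X$ \emph{has the homotopy groups of} $Y$ if $\pi_k(X)$ is isomorphic to $\pi_k(Y)$ for every $k\ge1$. The isomorphisms are not assumed to come from a map, so Whitehead's theorem does not apply. For every $n\ge2$ we prove the two following results.
\begin{itemize}
\item A finite-dimensional CW complex which has the homotopy groups of $\Sn n$ is homotopy equivalent to $\Sn n$ (corollary \ref{sphere}).
\item There is no algorithm deciding whether a simply connected finite complex has the homotopy groups of $\Sn n\vee\Sn n$ (corollary \ref{undecidable}).
\end{itemize}
The space $\prod_kK(\pi_k(\Sn n),k)$ shows that some finiteness is needed in the first result. Its skeleta show that no finite set of degrees would be enough, so the proof has to use infinitely many homotopy groups of $\Sn n$, most of which are unknown.

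What we use about them is that their ranks grow slowly, by a theorem of Burklund and Senger \cite{bs}. We would like to deduce that the mod $p$ homology of $\Omega X$ grows polynomially, because $X$ then satisfies Poincar\'e duality mod $p$. F\'elix, Halperin and Thomas \cite{fht2} proved that it otherwise grows at least like $\exp(\varepsilon\sqrt k)$. But this is too slow to give a contradiction, and it is invisible in the comparisons between homotopy and loop space homology of \cite{iriye} and \cite{bs}, which match the exponential rates of growth.

The idea is to count generators instead of dimensions. If $q(m)$ denotes, up to an additive constant, the number of algebra generators of $H^*(\Omega X;\F_p)$ of degree less than $m$, we show that every simply connected finite complex satisfies
\[q(2m)-q(m)\le C\log q\bigl(Cm\,q(2m)\bigr).\]
For this we introduce some chain complexes (in section \ref{sec:def}) and we bound their homology from below and from above (in section \ref{sec:bounds}). Applying the inequality twice turns a weak upper bound on $q$ into a strong one (see section \ref{sec:growth}), and the first result follows. We also obtain that $\CP^n$ is recognized by its homotopy groups, and that a finite complex with the homotopy groups of a simply connected compact homogeneous space is a Poincar\'e complex of the same dimension (see section \ref{sec:spheres}).

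The second result is independent of the first one. The James splitting decomposes the suspension of a loop space $\Omega\Sigma(A_1\vee\dots\vee A_g)$ into pieces indexed by words, and we glue those pieces together along the steps of a Turing machine (see sections \ref{sec:rewriting} and \ref{sec:wedges}). The closest earlier work is that of Anick \cite{anick}, who proved that one cannot decide whether two finite complexes have the same rational homotopy groups. Here the groups are the integral ones, and one of the two spaces is a prescribed wedge. It can also be a wedge of two Moore spaces, in which case all the homotopy groups involved are finite.

Note that we do not know whether a single Moore space is recognized by its homotopy groups.

\section{Remarks on loop space homology}\label{sec:remarks}

Until the end of section \ref{sec:growth} we fix a prime $p$ and a simply connected finite complex $X$, of dimension at most $N$ with $N\ge2$. We write
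\[\F=\F_p,\qquad H=H_*(\Omega X;\F),\qquad O=H^*(\Omega X;\F).\]
These are dual connected Hopf algebras of finite type, and $O$ is graded commutative. The graded dual of $V$ is written $V^\vee$, and its part of degree at most $t$ is written $V_{\le t}$. All constants may depend on $X$ and $p$.

\subsection{Depth and growth}

We will need three results from the literature.

\begin{proposition}[F\'elix--Halperin--Lemaire--Thomas \cite{fhlt}]\label{depth}
There is an integer $c\ge0$ such that $\Ext^c_H(\F,H)\ne0$.
\end{proposition}

\begin{proposition}[F\'elix--Halperin--Thomas \cite{fht1,fht2}]\label{dichotomy}
Either $\dim H_{\le k}$ is bounded by a polynomial in $k$, or there is an $\varepsilon>0$ such that $\dim H_{\le k}\ge\exp(\varepsilon\sqrt k)$ for all large $k$. In the first case $H^*(X;\F)$ is a Poincar\'e duality algebra.
\end{proposition}

\begin{proposition}[Burklund--Senger {\cite[theorem 1.13]{bs}}]\label{bs}
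For every simply connected space $Y$ of finite type, we have
\[\dim(\pi_k(Y)\otimes\F)\le\exp\bigl(O((\log k)^3)\bigr)\sum_{i<k}\dim H_i(\Omega Y;\F).\]
\end{proposition}

Using proposition \ref{depth} to force growth is the method of F\'elix, Halperin and Thomas. We use it here in a different, quantitative way.

\subsection{Truncated algebras}

Let $h$ be the smallest power of $p$ such that $h\ge N$.

\begin{proposition}\label{height}
Every $z\in O$ of positive degree satisfies $z^h=0$.
\end{proposition}

\begin{proof}
The Eilenberg--Moore spectral sequence gives an increasing filtration of $O$ whose $s$-th quotient is a subquotient of $(\Sigma^{-1}\widetilde H^*(X;\F))^{\otimes s}$, so it lies in degrees between $s$ and $s(N-1)$. This filtration is stable under the Steenrod operations \cite{rector}. An element $z$ of degree $d$ belongs to the $d$-th stage. If $p$ and $d$ are odd, then $z^2=0$. Otherwise $z^h$ is obtained from $z$ by Steenrod operations, so it belongs to the $d$-th stage as well, and it vanishes because $hd>d(N-1)$.
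\end{proof}

We call \emph{truncated algebra} a graded tensor product of algebras $\F[x_i]/(x_i^{e_i})$, with $x_i$ of positive degree, where $e_i=2$ if $x_i$ has odd degree and $e_i=p$ otherwise. The number of factors is its \emph{rank}.

We use freely the structure theory of connected Hopf algebras \cite{mm}, in particular the fact that such an algebra is free over any sub-Hopf algebra. Let $O'$ be a quotient Hopf algebra of a sub-Hopf algebra of $O$. By Borel's theorem and proposition \ref{height}, there is an isomorphism of algebras
\begin{equation}\label{borel}
O'\cong\bigotimes_i\F[z_i]/(z_i^{h_i}),
\end{equation}
where $h_i\le h$ is $2$ or a power of $p$. If the $z_i$ are primitive, this is a tensor product of Hopf algebras. The dual algebra $O'^\vee$ is then truncated, with generators dual to the nonzero powers $z_i^{p^k}$. In that case each $z_i$ accounts for at least one and at most $h$ generators of $O'^\vee$, and their degrees are at least the degree of $z_i$.

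\section{Definition of the algebras $O_m$ and of the complexes $D^m$}\label{sec:def}

For $m\ge1$, let $O_m$ be the subalgebra of $O$ generated by the elements of degree less than $m$. It is a sub-Hopf algebra, and $O$ is the union of the sequence
\[O_1\subseteq O_2\subseteq O_3\subseteq\cdots.\]
We define $q(m)$ to be the minimal number of generators of $O_m$, plus two (so that $\log q(m)$ is positive). By proposition \ref{height}, the algebra $O_m$ is finite-dimensional and vanishes in degrees above $hm\,q(m)$.

Being the dual of $H$, the space $O$ is an $H$-bimodule, and the $O_m$ are sub-bimodules. When we see them as modules, we place a cohomology class of degree $d$ in degree $-d$. We choose a resolution $P$ of $\F$ by free graded left $H$-modules, and we define
\[D^m=O_m\otimes_HP.\]
This complex has a homological degree, which is nonnegative, and an internal degree. The notation $H_j(D^m)_{\le t}$ refers to the internal degree.

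The complex $\operatorname{Hom}_H(P,H)$ is the graded dual of $O\otimes_HP$, which is the union of the $D^m$. By proposition \ref{depth}, this union has a nonzero homology class in homological degree $c$ and in some internal degree $t$. The class comes from $D^m$ for all large $m$. Therefore, with $c$ and $t$ \emph{independent of $m$}, we have
\begin{equation}\label{persist}
H_c(D^m)\to H_c(D^{2m})\text{ is nonzero in internal degree $t$, for all large $m$.}
\end{equation}

We have not used the left action yet. Let's consider the sub-Hopf algebra
\[E_m=(O_{2m}\hq O_m)^\vee\subseteq O_{2m}^\vee.\]
The algebra $O_{2m}\hq O_m$ vanishes in degrees strictly between $0$ and $m$, and it has $q(2m)-q(m)$ generators, all of degree less than $2m$. They are therefore primitive, so $E_m$ is a truncated algebra of finite rank at least $q(2m)-q(m)$.

The right $E_m$-module $O_{2m}^\vee$ is free, and the dual of a finite free module over $E_m$ is free. Hence $O_{2m}$ is a free left $E_m$-module, and $D^{2m}$ is a complex of free left $E_m$-modules. Moreover, the elements of $E_m$ of positive degree vanish on the subcoalgebra $O_m$, so they act by zero on it. Writing $\soc$ for the annihilator of the augmentation ideal, we obtain
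\begin{equation}\label{insocle}
D^m\subseteq\soc D^{2m}.
\end{equation}

\section{The two bounds}\label{sec:bounds}

We now estimate the size of the homology of $D^{2m}$ in two ways.

\paragraph{Lower bound}

The following proposition is a relative of the inequalities on Loewy lengths of Carlsson \cite{carlsson} and of Avramov, Buchweitz, Iyengar and Miller \cite{abim}, and its proof uses a form of Kelly's ghost lemma \cite{kelly}. The complex is not assumed to be finite, and this is important because $H$ may have infinite global dimension.

\begin{proposition}\label{lower}
Let $E$ be a truncated algebra of finite rank $r$, and let $D$ be a complex of free graded $E$-modules in nonnegative homological degrees. If $H_c(\soc D)\to H_c(D)$ is nonzero in internal degree $t$, then there is a $j\le c$ such that
\[\dim H_j(D)_{\le t}\ge2^{\lfloor r/(c+1)\rfloor/(p-1)}.\]
\end{proposition}

\begin{proof}
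We write $\mathfrak m$ for the augmentation ideal and $\omega_i=x_i^{e_i-1}$. The ideals $I_i=\omega_{i+1}\cdots\omega_rE$ form a chain
\[\soc E=I_0\subset I_1\subset\dots\subset I_r=E.\]
The inclusion $I_{i-1}\to I_i$ is the tensor product of identity maps with the inclusion $\F\omega_i\to\F[x_i]/(x_i^{e_i})$. This last map induces zero on $\Tor^{\F[x_i]/(x_i^{e_i})}_*(-,\F)$, because its target is free and $\omega_i$ is in the augmentation ideal. By the K\"unneth formula, the natural map
\begin{equation}\label{ghost}
H_*(I_{i-1}\otimes^{\mathbf L}_EV)\to H_*(I_i\otimes^{\mathbf L}_EV)
\end{equation}
is zero when $V$ is a module killed by $\mathfrak m$.

Suppose that $V'\to V\to V''$ is an exact triangle, that all composites of $a$ consecutive maps (\ref{ghost}) vanish for $V''$, and that all composites of $b$ of them vanish for $V'$. Then all composites of $a+b$ of them vanish for $V$. Indeed, after $a$ steps any class comes from $V'$, and the next $b$ steps kill it.

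Let $V$ be the quotient of $D$ obtained by dividing by the elements of internal degree greater than $t$, and then truncating above homological degree $c$. We have $H_j(V)=H_j(D)_{\le t}$ for $0\le j\le c$, and the other homology groups are zero. Let $\ell_j$ be the least integer such that $\mathfrak m^{\ell_j}H_j(V)=0$. Using the truncations of $V$ and the powers of $\mathfrak m$, we see that $V$ is an iterated extension of $\ell_0+\dots+\ell_c$ shifted modules killed by $\mathfrak m$. If this sum were at most $r$, the map $H_c(I_0\otimes^{\mathbf L}_EV)\to H_c(V)$ would be zero. As $I_0\otimes_ED=\soc D$, the composite
\[H_c(\soc D)\to H_c(D)\to H_c(V)\]
would then be zero too, which contradicts the hypothesis. Therefore we have $\ell_j>r/(c+1)$ for some $j$, and there is a homogeneous $y\in H_j(V)$ on which some monomial of length $\lfloor r/(c+1)\rfloor$ acts nontrivially.

We order the multi-indices by their sum, and then lexicographically. Let $a$ be the largest one such that $x^ay\ne0$. We claim that the elements $x^by$, where $b_i\le a_i$ for all $i$, are linearly independent. Given a nontrivial relation between them, we take the smallest $b$ occurring in it and we multiply by $x^{a-b}$. All the other terms vanish by maximality of $a$, and we get $x^ay=0$, a contradiction. Finally, the sum of the $a_i$ is at least $\lfloor r/(c+1)\rfloor$ and each of them is at most $p-1$. So at least $\lfloor r/(c+1)\rfloor/(p-1)$ of them are nonzero, which gives the bound.
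\end{proof}

\paragraph{Upper bound}

In the other direction, the homology is only polynomially large in the number of generators of $O$.

\begin{proposition}\label{upper}
For all $m\ge1$, $j\ge0$ and $t\in\Z$, we have
\[\dim H_j(D^m)_{\le t}\le\bigl(h\,q(M+1)\bigr)^j,\qquad\text{where }M=hm\,q(m)+|t|.\]
\end{proposition}

\begin{proof}
Let $O'=O\hq O_m$ and $K=O'^\vee$. Then $K$ is a normal sub-Hopf algebra of $H$, and $\F\otimes_KH=O_m^\vee$. The dual of a finite-dimensional connected Hopf algebra is a free module of rank one over it (see \cite[chapter 12]{margolis}). So the right $H$-module $O_m$ is isomorphic to $\F\otimes_KH$, shifted down by the top degree of $O_m$. As $H$ is free over $K$, it follows that
\[\dim H_j(D^m)_{\le t}\le\dim\Tor^K_j(\F,\F)_{\le M}.\]

We filter $O'$ by the powers of its augmentation ideal. The associated graded Hopf algebra is still of the form (\ref{borel}), and its generators are now primitive. The dual filtration of $K$ is multiplicative and finite in each degree. By section \ref{sec:remarks}, the algebra $\operatorname{gr}K$ is truncated, and the number $g$ of its generators of degree at most $M$ satisfies $g+1\le h\,q(M+1)$. Filtering the bar complex gives
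\[\dim\Tor^K_j(\F,\F)_{\le M}\le\dim\Tor^{\operatorname{gr}K}_j(\F,\F)_{\le M}.\]
The $\Tor$ of $\F[x]/(x^e)$ has dimension one in each homological degree, and in positive homological degrees its internal degree is at least the degree of $x$. Hence the right-hand side is at most the number of monomials of length $j$ in $g$ commuting variables, which is at most $(g+1)^j$.
\end{proof}

We can now compare the two bounds.

\begin{corollary}\label{key}
There is a positive integer $C$ such that, for every $m\ge1$,
\[q(2m)-q(m)\le C\log q\bigl(Cm\,q(2m)\bigr).\]
\end{corollary}

\begin{proof}
For large $m$, proposition \ref{lower} applies to $E_m$ and $D^{2m}$, because of (\ref{persist}) and (\ref{insocle}). Together with proposition \ref{upper} it gives
\[\left\lfloor\frac{q(2m)-q(m)}{c+1}\right\rfloor\le(p-1)\,c\,\log_2\Bigl(h\,q\bigl(2hm\,q(2m)+|t|+1\bigr)\Bigr).\]
The numbers $c$, $t$ and $h$ do not depend on $m$, and $q$ is nondecreasing, so this has the required form. The finitely many remaining values of $m$ are covered by enlarging $C$.
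\end{proof}

\section{Growth of the numbers $q(m)$}\label{sec:growth}

In this section we bring in the homotopy groups. The exponent $1/5$ below is enough for our purposes, and we have not tried to improve it.

\begin{proposition}\label{slow}
If $\dim(\pi_k(X)\otimes\F)\le\exp(k^{1/5})$ for all large $k$, then $H^*(X;\F)$ is a Poincar\'e duality algebra.
\end{proposition}

\begin{proof}
We start with a rough bound. By the Serre spectral sequences of the Postnikov tower of $\Omega X$, the Poincar\'e series $f$ of $H$ is bounded coefficientwise by that of $\prod_kK(\pi_{k+1}(X),k)$. The algebra $H^*(K(\pi,k);\F)$ is generated by Steenrod operations applied to at most $2\dim(\pi\otimes\F)$ classes, of degrees $k$ and $k+1$. The Milnor basis shows that the Steenrod algebra has dimension $\exp(O((\log d)^2))$ in degrees up to $d$. So the cohomology of the product has at most $\exp(C_1d^{1/5})$ generators of degree $d$, and for $0<s\le1$ we get
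\[\log f(e^{-s})\le\sum_{d\ge1}\exp(C_1d^{1/5})\,\frac{e^{-sd}}{1-e^{-sd}}\le\frac2s\sum_{d\ge1}\exp(C_1d^{1/5}-sd)\le\exp(C_2s^{-1/4}).\]
The last inequality holds because the maximum of $C_1d^{1/5}-sd/2$ is $O(s^{-1/4})$. We have $\dim H_{\le M}\le e^{sM}f(e^{-s})$, and for large $M$ we can take $s=(2C_2/\log M)^4$, which makes $\log f(e^{-s})$ at most $\sqrt M$. As $q(M)\le2+\dim H_{\le M}$, we obtain
\begin{equation}\label{rough}
\log q(M)\le C_3\frac M{(\log M)^4}\qquad\text{for all }M\ge2.
\end{equation}

Let's write $Q=q(2m)$. Substituting (\ref{rough}) in corollary \ref{key} gives
\[Q-q(m)\le C_4\frac{mQ}{(\log Q)^4}.\]
Hence we have either $Q\le2q(m)$ or $\log Q\le(2C_4m)^{1/4}$. By induction, it follows that $q(m)\le2m\exp((2C_4m)^{1/4})$ when $m$ is a power of two. Therefore $\log q(M)=O(M^{1/4})$.

We substitute this new bound in corollary \ref{key}, and we get
\[Q-q(m)\le C_5(mQ)^{1/4}.\]
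If $Q>2^{1/3}q(m)$, the left-hand side is at least $(1-2^{-1/3})Q$, and so $Q\le C_6m^{1/3}$. Another induction on the powers of two shows that $q(m)=O(m^{1/3})$.

Finally, proposition \ref{height} gives $\dim H_{\le k}\le h^{q(k+1)}=\exp(O(k^{1/3}))$. This excludes the second case of proposition \ref{dichotomy}.
\end{proof}

\section{Application to spheres}\label{sec:spheres}

A simply connected finite complex $Y$ is called \emph{elliptic} if $H_*(\Omega Y;\F_p)$ grows at most polynomially for every prime $p$. Spheres, and more generally simply connected homogeneous spaces of compact Lie groups, are elliptic \cite{fht2}. By the dimension of a Poincar\'e complex we mean the degree of its fundamental class.

\begin{proposition}\label{poincare}
Let $X$ be a finite-dimensional CW complex which has the homotopy groups of an elliptic complex $Y$. Then $X$ and $Y$ are Poincar\'e complexes of the same dimension.
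\end{proposition}

\begin{proof}
The space $X$ is simply connected and its homotopy groups are finitely generated. So its homology is finitely generated, and we can assume that it is a finite complex. By propositions \ref{bs} and \ref{slow}, for every prime $p$ the algebra $H^*(X;\F_p)$ satisfies Poincar\'e duality, in some dimension $d_p$.

We have $H_{d_p-1}(X;\F_p)\cong H^1(X;\F_p)=0$ and $H_{d_p+1}(X;\F_p)=0$. Hence $H_{d_p}(X;\Z)$ has rank one and no $p$-torsion. It follows that $d_p$ is the top degree $d$ of the rational homology of $X$, for every $p$, and that $H_d(X;\Z)\cong\Z$. The cap product with a generator is an isomorphism modulo every prime, so it is an isomorphism over $\Z$.

The same argument applies to $Y$. Moreover $Y$, and hence $X$, has only finitely many nonzero rational homotopy groups (see \cite[section 33]{fht3}). For such a finite complex we have
\[d=\sum_{k\text{ odd}}k\,\operatorname{rank}\pi_k-\sum_{k\text{ even}}(k-1)\operatorname{rank}\pi_k\]
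(see \cite[section 32]{fht3}), so the two dimensions agree.
\end{proof}

\begin{corollary}\label{sphere}
For $n\ge2$, a finite-dimensional CW complex which has the homotopy groups of $\Sn n$ is homotopy equivalent to $\Sn n$.
\end{corollary}

\begin{proof}
It is an $(n-1)$-connected Poincar\'e complex of dimension $n$. A generator of its $n$-th homotopy group is therefore a homology equivalence between simply connected spaces.
\end{proof}

\begin{corollary}
A finite-dimensional CW complex $X$ which has the homotopy groups of $\CP^n$ is homotopy equivalent to $\CP^n$.
\end{corollary}

\begin{proof}
We choose a map $X\to\CP^\infty$ which is an isomorphism on $\pi_2$. Its homotopy fiber is a circle bundle over $X$ having the homotopy groups of $\Sn{2n+1}$, so it is equivalent to $\Sn{2n+1}$. The Euler class of this spherical fibration is $ex^{n+1}$, where $x$ generates $H^2(\CP^\infty;\Z)$. As $X$ is finite-dimensional, the Gysin sequence forces $e=\pm1$ and $H^*(X;\Z)=\Z[x]/(x^{n+1})$. The map then factors through $\CP^n$ up to homotopy, and the factorization is a homology equivalence.
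\end{proof}

\section{Wedges and rewriting systems}\label{sec:rewriting}

We now fix a connected, non-contractible finite complex $A$ which is the suspension of a pointed finite complex, and we write $A^j$ for its $j$-th smash power. The first step is to keep track of loop spaces using power series.

\begin{definition}
A simply connected space $X$ \emph{has type} $f\in\Z[[t]]$ if there are natural numbers $m_j$ such that
\[\Omega X\simeq\prod_{j\ge1}(\Omega\Sigma A^j)^{m_j}\qquad\text{and}\qquad f=\prod_{j\ge1}(1-t^j)^{m_j}.\]
\end{definition}

The series $f$ determines the $m_j$, so two spaces of the same type have equivalent loop spaces. Types are multiplicative under products. By the Hilton--Milnor theorem and Witt's formula (see \cite[chapter XI]{whitehead}), a wedge containing $w_j$ copies of $\Sigma A^j$ for each $j\ge1$ has type $1-\sum_jw_jt^j$. We also recall Ganea's decomposition \cite{ganea}, valid for simply connected spaces:
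\begin{equation}\label{ganea}
\Omega(X_1\vee X_2)\simeq\Omega X_1\times\Omega X_2\times\Omega\Sigma(\Omega X_1\wedge\Omega X_2).
\end{equation}

\begin{proposition}\label{wedge}
If $X_1$ and $X_2$ have types $f_1$ and $f_2$, then $X_1\vee X_2$ has type $f_1+f_2-1$.
\end{proposition}

\begin{proof}
The James splitting $\Sigma\Omega\Sigma A^j\simeq\bigvee_{i\ge1}\Sigma A^{ij}$ (see \cite{james,whitehead}) and the splitting of a suspended product show that $\Sigma\Omega X_i$ is a wedge of spaces $\Sigma A^j$, counted by the series $1/f_i-1$. Hence $\Sigma(\Omega X_1\wedge\Omega X_2)$ is such a wedge too, counted by the product of those two series. By (\ref{ganea}), the type of $X_1\vee X_2$ is
\[f_1f_2\bigl(1-(1/f_1-1)(1/f_2-1)\bigr)=f_1+f_2-1.\qedhere\]
\end{proof}

Let's consider two finite alphabets $L$ and $R$, whose letters have positive integer weights, and a finite set $S$ of states. The weight $|u|$ of a word is the sum of the weights of its letters. A \emph{configuration} is an expression $usv$, where $u$ is a word in $L$, $s$ is a state and $v$ is a word in $R$. Its weight is $|u|+|v|$. A \emph{rewriting system} is a finite set of rules, each of which has one of the forms
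\[usv\to u's'v'\quad\text{with }|u|+|v|=|u'|+|v'|,\qquad\text{or}\qquad usv\to\star.\]
The weight of a rule is the weight of its left-hand side.

For $j\ge0$ we define a finite graph $\Gamma_j$, pointed by $\star$, whose other vertices are the configurations of weight $j$. Given a rule $\gamma\to\gamma'$ and two words $u_0$ and $v_0$ such that $u_0\gamma v_0$ has weight $j$, there is an edge from $u_0\gamma v_0$ to $u_0\gamma'v_0$ (or to $\star$, if $\gamma'=\star$).

\begin{proposition}\label{realize}
Let $A_L=\bigvee_{a\in L}A^{|a|}$, $A_R=\bigvee_{a\in R}A^{|a|}$ and $B=\Sigma A_L\times\Sigma A_R$. From a rewriting system and an integer $w\ge1$, one can construct a simply connected finite complex $X$ such that
\[\Omega X\simeq\Omega B\times\Omega F,\qquad\text{where }F\simeq\bigvee_{j\ge0}\Gamma_j\wedge\Sigma A^{j+w}.\]
\end{proposition}

\begin{proof}
Let $G_L$ and $G_R$ be topological groups modelling $\Omega\Sigma A_L$ and $\Omega\Sigma A_R$. We consider the pointed left $G_L$-space and the pointed right $G_R$-space
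\[M_L=(G_L)_+\wedge\Sn1,\qquad M_R=\Sn1\wedge(G_R)_+.\]
For $a\in L$, the canonical map $A^{|a|}\to G_L$ and the splitting $M_L\simeq\Sn1\vee\Sigma G_L$ give a map $\Sn1\wedge A^{|a|}\to M_L$. We extend it to an equivariant map $\lambda_a:M_L\wedge A^{|a|}\to M_L$. For a word $u$, we define $\lambda_u:M_L\wedge A^{|u|}\to M_L$ by composition, in such a way that the empty word gives the identity and that
\begin{equation}\label{concat}
\lambda_{u_0u}=\lambda_u\circ(\lambda_{u_0}\wedge\mathrm{id}).
\end{equation}
Let $e_u:\Sn1\wedge A^{|u|}\to M_L$ be the restriction of $\lambda_u$ to the unit of $G_L$. Over any field, the homology of $G_L$ is the tensor algebra on the reduced homology of $A_L$, by the Bott--Samelson theorem, and $\lambda_a$ induces right multiplication up to sign. Hence the $e_u$ form a homology equivalence $\bigvee_u\Sn1\wedge A^{|u|}\to M_L$. We define $\rho_v:A^{|v|}\wedge M_R\to M_R$ and $e'_v:A^{|v|}\wedge\Sn1\to M_R$ symmetrically.

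As $A$ is a suspension, we can write $\Sigma A^w=\Sigma^2K$ with $K$ finite. We set
\[V_0=\bigvee_{s\in S}M_L\wedge M_R\wedge K,\qquad V_1=\bigvee_{\gamma\to\gamma'}M_L\wedge A^{|\gamma|}\wedge M_R\wedge K.\]
There are two equivariant maps $d_0,d_1:V_1\to V_0$. On the summand of the rule $usv\to u's'v'$, the map $d_0$ is $\lambda_u\wedge\rho_v\wedge K$, with values in the summand $s$, and the map $d_1$ is $\lambda_{u'}\wedge\rho_{v'}\wedge K$, with values in the summand $s'$. For a rule $usv\to\star$, the map $d_0$ is the same and $d_1$ is constant. We define $F$ to be the pointed homotopy coequalizer of $d_0$ and $d_1$.

The maps $e_{u_0}$ and $e'_{v_0}$ split $V_0$ into one copy of $\Sigma A^{j+w}$ for each configuration of weight $j$, and they split $V_1$ into one copy of $\Sigma A^{j+w}$ for each edge of $\Gamma_j$. Indeed they give homology equivalences, and all the spaces involved are double suspensions. By (\ref{concat}) and its analogue for $\rho$, the maps $d_0$ and $d_1$ send the summand of an edge by the identity to the summands of its source and of its target. This gives the description of $F$.

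We define $X$ to be the Borel construction of $F$ for the group $G_L\times G_R$. It fibers over $B$ with fiber $F$, and the base point of $F$ gives a section, hence $X$ is simply connected and $\Omega X\simeq\Omega B\times\Omega F$. The Borel construction of a free pointed space $(G_L\times G_R)_+\wedge Z$ is $B\vee Z$. So $X$ is obtained, up to homotopy, from $B\vee\bigvee_S\Sigma A^w$ by attaching one reduced cylinder on $\Sigma A^{w+|\gamma|}$ for each rule. The maps $\lambda_a$ and $\rho_a$ are given by the action of a loop minus the identity, so the attaching maps are iterated generalized Whitehead products of the inclusions of the summands. They have explicit piecewise linear representatives, and therefore a finite simplicial complex equivalent to $X$ can be computed from the rewriting system and $w$.
\end{proof}

A rewriting system is \emph{deterministic} if every configuration is the source of at most one edge. In that case all cycles of the $\Gamma_j$ are directed. We write $l(t)$, $r(t)$ and $n(t)$ for the polynomials counting the letters of $L$, the letters of $R$ and the rules, according to their weights.

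\begin{proposition}\label{type}
Let $X$ be the complex associated with a deterministic rewriting system and with $w\ge1$. Then we have $\Omega X\simeq\Omega X_0\times U$, where $X_0$ has type
\[(1-l(t))(1-r(t))-t^w\bigl(\#S-n(t)\bigr),\]
and where $U$ is a connected space which is weakly contractible if and only if no $\Gamma_j$ contains a cycle.
\end{proposition}

\begin{proof}
Each component of $\Gamma_j$ is either a tree or homotopy equivalent to a circle, and the component of $\star$ is a tree. The number $a_j$ of the other components which are trees is the number of configurations of weight $j$ minus the number of edges. Hence we have
\[\sum_ja_jt^j=\frac{\#S-n(t)}{(1-l(t))(1-r(t))}.\]
We can write $F\simeq F_0\vee F_1$, where $F_0$ has $a_j$ summands $\Sigma A^{j+w}$ for each $j$, and $F_1$ has one summand $\Sn1_+\wedge\Sigma A^{j+w}$ for each cycle of $\Gamma_j$. The space $X_0=B\times F_0$ has the required type. The projection $F\to F_0$ has a section, so we have $\Omega F\simeq\Omega F_0\times U$, where $U$ is the loop space of its homotopy fiber. Finally, $A$ has nonzero reduced homology over some field, so this projection is an equivalence exactly when there is no cycle.
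\end{proof}

\section{Application to wedges of two spheres}\label{sec:wedges}

A deterministic Turing machine gives a deterministic rewriting system. Both $L$ and $R$ are the tape alphabet, all letters having the same weight, and in the configuration $usv$ the head is on the first letter of $v$. An instruction moving right gives a rule $sa\to a's'$, and an instruction moving left gives a rule $bsa\to s'ba'$ for each letter $b$. We say that the machine \emph{has a cycle} if one of the graphs $\Gamma_j$ does. The next proposition is a variant of the halting problem. We include a proof because the cycle is allowed to pass through any configuration.

\begin{proposition}\label{cycle}
There is no algorithm deciding whether a deterministic Turing machine has a cycle.
\end{proposition}

\begin{proof}
Let $T$ be a machine working on a one-sided tape. We construct a machine $T'$ which has a cycle if and only if $T$ halts on the empty input. Its letters are a marker $\#$ and the pairs consisting of a bit and of a symbol used to write the configurations of $T$. It never writes or erases a marker. It works in rounds, each of which is a sweep to the right until it meets a marker, followed by a sweep to the left until it meets a marker. There are two kinds of rounds.
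\begin{itemize}
\item An \emph{initializing} round overwrites the cells between the two markers with the initial configuration of $T$, and it sets all their bits to $0$. The next round is a simulating one.
\item A \emph{simulating} round changes one bit from $0$ to $1$ and performs one step of $T$. The machine stops if there is no such bit, or if the step needs more room. If the halting state of $T$ has been seen, the next round is an initializing one, and otherwise it is a simulating one.
\end{itemize}
If $T$ halts, two markers which are far enough apart give a cycle. Conversely, the head cannot move in one direction forever along a cycle, so a cycle consists of complete rounds between two consecutive markers. Simulating rounds decrease the number of bits equal to $0$, so one of the rounds is an initializing one. The computation following it is the computation of $T$ on the empty input. It leads to an initializing round again, hence $T$ halts.
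\end{proof}

It remains to correct the type, so that it does not depend on the machine.

\begin{proposition}\label{reduction}
Let $Y=\Sigma A\vee\Sigma A$. From a deterministic Turing machine, one can construct a simply connected finite complex $X$ with the following properties. If the machine has no cycle, then $\Omega X\simeq\Omega Y$. If it has a cycle, then $\pi_k(X)$ is not isomorphic to $\pi_k(Y)$ for some $k$.
\end{proposition}

\begin{proof}
Suppose that the machine has $g$ letters, $\sigma$ states, $n_1$ rules involving one cell and $n_2$ rules involving two cells, and let $m=2g+\sigma$.

We first use an auxiliary system. It has one state $s$, the alphabet $L$ has one letter of weight $1$, and the alphabet $R$ has two letters, of weights $1$ and $2$. We choose $m$ distinct words $v$ in $R$ of the same weight $i$, we take the rules $sv\to\star$, and we set $w=3$. None of those words is a prefix of another one, so the system is deterministic, and it has no cycle. Let $\ell=i+3$. By proposition \ref{type}, we get a finite complex $X_1$ of type
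\[(1-t)(1-t-t^2)-t^3(1-mt^i)=1-2t+mt^\ell.\]

Next, let $X_2$ be the wedge of $g^2+n_1$ copies of $\Sigma A^{2\ell}$ and of $n_2$ copies of $\Sigma A^{3\ell}$. Its type is
\[1-(g^2+n_1)t^{2\ell}-n_2t^{3\ell}.\]

Finally, let $X_3$ be the complex associated with the machine, where all letters have weight $\ell$ and $w=\ell$. We have $\Omega X_3\simeq\Omega X_0\times U$, where $X_0$ has type
\[(1-gt^\ell)^2-t^\ell(\sigma-n_1t^\ell-n_2t^{2\ell})=1-mt^\ell+(g^2+n_1)t^{2\ell}+n_2t^{3\ell}.\]

We define $X=X_1\vee X_2\vee X_3$. By proposition \ref{wedge}, the space $X_1\vee X_2\vee X_0$ has type $1-2t$, which is the type of $Y$. If the machine has no cycle, then $\Omega X_3\simeq\Omega X_0$, and (\ref{ganea}) gives $\Omega X\simeq\Omega Y$.

In general $\Omega X_0$ is a retract of $\Omega X_3$. Applying (\ref{ganea}) to $X_1\vee X_2$ and $X_3$, we see that $\Omega Y\times U$ is a retract of $\Omega X$. So $\pi_k(Y)\oplus\pi_{k-1}(U)$ is a direct summand of $\pi_k(X)$. If the machine has a cycle, then $\pi_{k-1}(U)\ne0$ for some $k$, and we conclude because a finitely generated abelian group is not isomorphic to a proper direct summand of itself.
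\end{proof}

We now combine this with proposition \ref{cycle}, taking for $A$ either $\Sn{n-1}$ or a Moore space.

\begin{corollary}\label{undecidable}
Let $Y$ be either $\Sn n\vee\Sn n$ with $n\ge2$, or the wedge of two copies of the Moore space $\Sn{n-1}\cup_de^n$ with $n\ge4$ and $d\ge2$. There is no algorithm which, given a simply connected finite simplicial complex $X$, decides whether $X$ has the homotopy groups of $Y$.
\end{corollary}

\end{document}
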